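\documentclass{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\sA{{\mathcal A}}
\newcommand\sC{{\mathcal C}}
\newcommand\sF{{\mathcal F}}
\newcommand\sG{{\mathcal G}}
\newcommand\sH{{\mathcal H}}
\newcommand\sI{{\mathcal I}}
\newcommand\sJ{{\mathcal J}}
\newcommand\sK{{\mathcal K}}
\newcommand\sM{{\mathcal M}}
\newcommand\sO{{\mathcal O}}
\newcommand\sS{{\mathcal S}}
\newcommand\bC{{\mathbb C}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\fa{{\mathfrak a}}
\newcommand\fb{{\mathfrak b}}
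\newcommand\fc{{\mathfrak c}}
\newcommand\fp{{\mathfrak p}}
\newcommand\fz{{\mathfrak z}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}

\title[Semipositive normal bundles and algebraic dimension]{Submanifolds with semipositive normal bundles and a sharp bound for the algebraic dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

A submanifold $Z$ with positive normal bundle should force the ambient compact K\"ahler manifold $X$ to carry many meromorphic functions. Peternell \cite{Pe12} expressed this in terms of the algebraic dimension $a(X)$.

\begin{conjecture}\label{conj}
If a compact K\"ahler manifold $X$ has a compact submanifold $Z\neq X$ of dimension $d\geq 1$ whose normal bundle is ample, then $a(X)\geq d+1$.
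\end{conjecture}

The case of hypersurfaces is classical. Oguiso and Peternell \cite{OP04} treated curves in threefolds, apart from simple non-Kummer threefolds, and Barlet and Magn\'usson \cite{BM04} obtained results when $X$ has a suitable covering family of cycles. The main theorem of \cite{Pe12} says that $X$ is projective if $Z$ moves in a covering family, if $Z$ is uniruled, or if $X$ is hyperk\"ahler with $a(X)\geq 1$. Lin \cite{Li24} solved the related problem on the dual K\"ahler cone for Ricci-flat manifolds, and partially for threefolds.

A manifold carrying an ample bundle is projective, so the conjecture only concerns algebraic $Z$. Here we allow $Z$ to be non-algebraic, with a normal bundle that is trivial along the fibers of a fibration and ample on its base. We write $q(F)=h^1(F,\sO_F)$.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold of dimension $n$ and $Z\neq X$ a compact submanifold. Let $f:Z\to B$ be a surjective holomorphic map with connected fibers to a normal projective variety of positive dimension. Suppose that $N_{Z/X}\simeq f^*V$, where the vector bundle $V$ is ample, or merely generically ample. If the general fiber $F$ has surjective Albanese map, then
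$$a(X)\ \geq\ n-\dim F-q(F)\ \geq\ n-2\dim F.$$
\end{theorem}

Generic ampleness is defined in Section 2. The special case $f=\mathrm{id}$ gives Conjecture \ref{conj} and removes the additional hypotheses from Peternell's theorem.

\begin{corollary}
In the situation of Conjecture \ref{conj}, $X$ is projective.
\end{corollary}

Our main interest lies in the case $\dim F>0$. The condition on $F$ is automatic for an algebraic reduction, and we find that the algebraic codimension at most doubles when we pass from $Z$ to $X$.

\begin{theorem}\label{double}
Let $X$ be a compact K\"ahler manifold and $Z\neq X$ a compact submanifold which maps holomorphically onto a projective variety of dimension $a(Z)$. If $N_{Z/X}$ is globally generated and has no trivial direct summand, then
$$\dim X-a(X)\ \leq\ 2\,\bigl(\dim Z-a(Z)\bigr).$$
\end{theorem}

One might expect $f$ to extend to a fibration of $X$ over a projective base, which would give $a(X)\geq n-\dim F$. This is false, and the factor $2$ is optimal.

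\begin{theorem}\label{sharp}
Let $k\geq 2$ and $n\geq 2k$, or $k=1$ and $n\geq 4$. Then there are data as in Theorem \ref{main}, with $V$ ample and $\dim F=k$, such that $a(X)=n-2k$. For $k\geq 2$ they also give equality in Theorem \ref{double}.
\end{theorem}

We also show that Theorem \ref{double} fails if the algebraic reduction of $Z$ is only meromorphic. We do not know whether the bound $n-2\dim F$ in Theorem \ref{main} needs the hypothesis on the Albanese map; see Question \ref{qu}.

The difficulty is that $F$ need not deform out of $Z$, the obstructions coming from $H^1(F,\sO_F)$. In Section 3 we use these obstructions to define a filtration of the structure sheaf of each power $X^m$. In Section 4 we show that it determines a subvariety $M_m\subset X^m$ of dimension at most $m(\dim F+q(F))+O(1)$. In Section 5 the fibers of $M_{m+1}\to M_m$, for $m$ large, yield a covering family of $X$ with Moishezon parameter space. Section 6 contains the examples.

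The dimension estimate is modelled on the algebraicity criteria of Hartshorne \cite{Ha68}, Bost \cite{Bo01} and Bogomolov--McQuillan \cite{BMc16}. The idea of transferring such criteria to K\"ahler manifolds by Demailly's mass concentration \cite{De93} is due to Ou \cite{Ou25}; see also \cite{CP25}. The way in which we exclude a nef class in Proposition \ref{moish} is a transcendental relative of Ottem's proof \cite{Ot16} that curves with ample normal bundle in projective manifolds are big.

\section{Preliminaries}

\noindent
We use the following conventions and known facts.

\vskip .2cm \noindent
(1) Manifolds are connected, and a variety is an irreducible reduced compact complex space. A \emph{model} of a variety $M$ in Fujiki's class $\sC$ is a blow-up $\tilde M\to M$ of a non-zero coherent ideal such that $\tilde M$ is a K\"ahler manifold. On a suitable model, finitely many given meromorphic maps become holomorphic and finitely many given non-zero ideals become invertible \cite{Hi75}, \cite{Va89}. We often denote a cohomology class and its pull-backs by the same letter.

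\vskip .2cm \noindent
(2) If $M\to M'$ is a surjective map of varieties, then by \cite[Theorem 3.8]{Ue75}
\begin{equation}\label{ueno}
a(M')\leq a(M)\leq a(M')+\dim M-\dim M'.
\end{equation}

\vskip .2cm \noindent
(3) On a suitable model, a big $(1,1)$-class is the sum of a K\"ahler class and an effective $\mathbb R$-divisor \cite{DP04}. Let $\alpha$ be a nef class which has degree $0$ on all curves. On a projective manifold this forces $\alpha=0$, as one sees by intersecting with hyperplanes. In general, therefore, $g^*\alpha=0$ for every holomorphic map $g$ from a compact K\"ahler manifold whose image is Moishezon.

\vskip .2cm \noindent
(4) A vector bundle on a normal projective variety $B$ is \emph{generically ample} if, for some very ample linear systems $|H_1|,\dots,|H_{\dim B-1}|$, it is ample on the curve cut out by general members.

\vskip .2cm \noindent
(5) Let $f:Y\to C$ be a surjective map with connected fibers from a compact K\"ahler manifold to a smooth curve. The sheaves $R^if_*\omega_{Y/C}$ are locally free \cite{Ta95} and weakly positive, hence nef \cite{MT09}. By relative duality, all $R^if_*\sO_Y$ are locally free with nef duals.

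\vskip .2cm
Two general statements will be needed in Section 4. The proof of the first maximizes a volume-type function against a curve class, as in \cite{LX16}, but with one term for each subvariety.

\begin{proposition}\label{nef}
A non-projective compact K\"ahler manifold $X$ carries a non-zero nef class which has degree $0$ on all curves.
\end{proposition}

\begin{proof}
Suppose that there is no such class. Since the nef cone has a compact slice, some effective $1$-cycle $\Gamma$ is positive on all non-zero nef classes. We shall find a rational K\"ahler class, contradicting Kodaira's theorem.

Let $S_1=X,S_2,\dots$ be subvarieties of dimensions $d_i>0$ which represent all cohomology classes of positive-dimensional subvarieties, with repetitions allowed. Each $P_i(x)=x^{d_i}\cdot S_i$ is a rational polynomial on $H^2(X,\bC)$. Fix a K\"ahler class $\omega_0$ and put
$$\Phi(x)=\sum_{i\geq 1}\frac{2^{-i}}{d_i}\log\frac{P_i(x)}{P_i(\omega_0)}-x\cdot\Gamma$$
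for $x$ nef. The functions $d_i^{-1}\log(P_i(x)/P_i(\omega_0))$ are bounded above by $\log\|x\|+O(1)$ and are locally bounded on the K\"ahler cone, uniformly in $i$. So $\Phi$ is upper semicontinuous, is finite on the K\"ahler cone, and tends to $-\infty$ at infinity. A nef class on which no $P_i$ vanishes is K\"ahler \cite{DP04}, so $\Phi=-\infty$ on the boundary. Hence $\Phi$ attains its maximum at a K\"ahler class $\omega$.

Comparing forms pointwise gives $P_i(\omega+y)/P_i(\omega)=1+O(\|y\|)$ for small $y\in H^2(X,\bC)$, uniformly in $i$. Thus the formula defines a holomorphic function $\Phi$ near $\omega$ in $H^2(X,\bC)$. Its derivatives at $\omega$ in the directions of type $(2,0)$ and $(0,2)$ vanish, so $\omega$ is a critical point. For $y$ real of type $(1,1)$ and $\sigma\in H^{2,0}$, the Hessian of $d_i^{-1}\log P_i$ takes at $y+\sigma+\bar\sigma$ the value
$$(d_i-1)\frac{\omega^{d_i-2}(y^2+2\sigma\bar\sigma)\cdot S_i}{P_i(\omega)}-d_i\Bigl(\frac{\omega^{d_i-1}y\cdot S_i}{P_i(\omega)}\Bigr)^2.$$
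The part involving $\sigma$ is $\geq 0$. The part involving $y$ is $\leq 0$, by the Hodge index inequality on a model of $S_i$. For $i=1$ both parts are definite. So the Hessian of $\Phi$ is non-degenerate, and $\omega$ is an isolated critical point.

The linear automorphisms of $H^2(X,\bC)$ which preserve all $P_i$ form an algebraic group defined over $\bQ$. Its elements near the identity preserve $\Phi$, hence fix $\omega$. So $\omega$ lies in the subspace annihilated by its Lie algebra, and this subspace is defined over $\bQ$. The Lie algebra contains the operator acting by $r-s$ on $H^{r,s}$, so the subspace lies in $H^{1,1}$. Its rational points near $\omega$ are K\"ahler classes.
\end{proof}

The second statement is a variant of mass concentration \cite{De93}.

\begin{lemma}\label{mass}
Let $M$ be a variety of dimension $\nu$ in class $\sC$, let $\fb\subset\sO_M$ be an ideal whose zero set is one point, and let $\tilde M$ be a model with $\fb\sO_{\tilde M}=\sO(-G)$. If $\theta$ is a nef and big class on $\tilde M$ and $\lambda>0$ satisfies $(\theta-\lambda G)^\nu>0$, then $\theta-\lambda G$ is big.
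\end{lemma}

\begin{proof}
The inequality is an open condition on $(\theta,\lambda)$. So it suffices to show that $\theta-\lambda G$ is pseudo-effective when $\theta$ is the class of a K\"ahler form $\kappa$.

Let $h_1,\dots,h_r$ generate $\fb$ near its zero. Put $\psi_\delta=\chi\log(\delta+\sum|h_i|^2)$ for $\delta\geq 0$, where $\chi$ is a cut-off function equal to $1$ on a neighborhood $U$ of $G$. For $\delta>0$, the smooth form $\kappa_\delta=\kappa+\lambda dd^c\psi_\delta$ is K\"ahler on $U$. As $\delta\to 0$, it converges locally uniformly outside $G$ to the restriction of a smooth form on $\tilde M$ in the class $\theta-\lambda G$. After shrinking $U$ we therefore have $\int_U\kappa_\delta^\nu<\theta^\nu$ for small $\delta$.

Fix a neighborhood $U'\Subset U$ of $G$. By Yau's theorem there are K\"ahler forms $\kappa+dd^cu_\delta$ with $\sup u_\delta=0$ and $(\kappa+dd^cu_\delta)^\nu>\kappa_\delta^\nu$ on $U'$. The function $u_\delta-\lambda\psi_\delta$ has no local maximum in $U'$, since at such a point $\kappa+dd^cu_\delta\leq\kappa_\delta$. Hence
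$$u_\delta\leq\lambda\psi_\delta-\lambda\inf_{\partial U'}\psi_0\quad\text{on }U'.$$
An $L^1$-limit $u$ of a subsequence then satisfies $\kappa+dd^cu\geq\lambda[G]$.
\end{proof}

In this situation $(-G)^\nu=-e(\fb)$, where $e(\fb)$ is the Samuel multiplicity \cite[1.6.B]{La04}.

\section{Unipotent sheaves}

In this section and the next we work in the setting of Theorem \ref{main}, with $k=\dim F$ and $q=q(F)$. Since the Albanese map of $F$ is onto, $q\leq k$ and
\begin{equation}\label{cup}
\Lambda^2H^1(F,\sO_F)\longrightarrow H^2(F,\sO_F)\quad\text{is injective.}
\end{equation}
The hypothesis on $F$ will not be used in any other way.

Let $C\subset B$ be a general complete intersection curve on which $V$ is ample. By Bertini's theorem $C$ and $Y=f^{-1}(C)$ are manifolds. We keep the name $f$ for $Y\to C$ and set
$$V_1=N_{C/B},\qquad V_2=V|_C,\qquad R=R^1f_*\sO_Y.$$
The bundles $V_1$ (which may be zero) and $V_2$ are ample, and $R^*$ is nef of rank $q$.

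Give weights $1$ and $2$ to the ideals of $Y$ and $Z$ in $X$, and let $\sJ^j\subset\sO_X$ be the sum of their products of weight at least $j$. The associated graded algebra is $f^*\sS$, where
$$\sS=\bigoplus_j\sS_j=\Sym(V_1^*\oplus V_2^*),$$
with $V_1^*$ in degree $1$ and $V_2^*$ in degree $2$.

For $m\geq 1$ let $Y_m=Y\times_C\dots\times_CY\subset X^m$, with ideal $\sI$ and projection $f_m:Y_m\to C$. This is a local complete intersection, flat over $C$ with general fiber $F^m$. Hence it is a variety. By the K\"unneth formula all $R^if_{m*}\sO$ are locally free. Therefore, for every coherent sheaf $\sM$ on $C$,
\begin{equation}\label{proj}
f_{m*}f_m^*\sM=\sM,\qquad R^1f_{m*}f_m^*\sM=\sM\otimes R^{\oplus m}.
\end{equation}
By a \emph{projection} $p:X^{m'}\to X^m$ we mean the projection onto $m$ of the factors. The identity is allowed.

\begin{definition}
A coherent sheaf on $X^m$ is \emph{basic} if it is of the form $f_m^*\sM$. It is \emph{unipotent of length $\leq l$} if it has a filtration by coherent subsheaves with $l$ quotients, all basic. A coherent ideal $\fa\subset\sO=\sO_{X^m}$ is \emph{admissible} if $\sO/\fa$ is unipotent.
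\end{definition}

\begin{lemma}\label{unip}
\begin{enumerate}
\item Kernels and cokernels of maps between unipotent sheaves are unipotent. Passing to a unipotent subsheaf or quotient does not increase the length.
\item The sheaf $\sO/\sI^j$ is unipotent of length $\leq 3j$.
\item Sums and products of admissible ideals are admissible. If $p:X^{m'}\to X^m$ is a projection and $\fa$, $\fa'$ are admissible on $X^m$, $X^{m'}$, then $p^*\fa+\fa'$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi:\sH\to\sH'$ be a map between sheaves of lengths $\leq l$ and $\leq l'$. We show by induction on $l+l'$ that the kernel has length $\leq l$ and the cokernel has length $\leq l'$. If $l=l'=1$, this holds because $f_m^*$ is exact and, by \eqref{proj}, fully faithful.

If $l>1$, let $\sH_0\subset\sH$ be the first step of the filtration. Apply the induction hypothesis to $\sH_0\to\sH'$, and then to $\sH/\sH_0\to\sH'/\varphi(\sH_0)$. If $l=1<l'$, let $\sH'_0\subset\sH'$ be the first step. Apply it to $\sH\to\sH'/\sH'_0$, and then to $\varphi^{-1}(\sH'_0)\to\sH'_0$. The second assertion follows, since a subsheaf is the kernel of the map to its cokernel, and dually.

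(2) Give weights $1,2,3$ to the ideals of $Y_m\subset Y^m\subset Z^m$ in $X^m$. Locally they are generated by nested parts of one regular sequence. So the graded algebra of the resulting filtration is the symmetric algebra of the sum of the three successive conormal bundles, restricted to $Y_m$. These bundles are pull-backs from $C$. In particular $\sI/\sI^2$ is filtered by pull-backs of vector bundles. The same holds for its symmetric powers, so $\sO/\sI^j$ is unipotent. The elements of weight $\geq 3j$ lie in $\sI^j$, and (1) gives the bound on the length.

(3) We claim that $\Tor_i(p^*\sH,\sH')$ is unipotent whenever $\sH$ and $\sH'$ are. By (1) and the long exact sequences we may assume that $\sH=f_m^*\sM$ and $\sH'=f_{m'}^*\sM'$. Using resolutions on $C$, we may further assume that $\sM$ and $\sM'$ are locally free. The sheaf in question is then $f_{m'}^*(\sM\otimes\sM')\otimes p^*\Lambda^i(\sI/\sI^2)$, which is unipotent. The case $i=0$ gives the assertions about sums. For products use the exact sequence
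$$0\to\Tor_1(\sO/\fa,\sO/\fb)\to\fa/\fa\fb\to\sO/\fb\to\sO/(\fa+\fb)\to 0.$$
\end{proof}

Let $\sF^j\subset\sO_{X^m}$ be the largest admissible ideal whose restriction to the diagonal $X\subset X^m$ is contained in $\sJ^j$. It exists and contains $\sI^j$, by Lemma \ref{unip} and the Noetherian property of coherent ideals on a compact space. Moreover $\sF^j\sF^{j'}\subset\sF^{j+j'}$. Maximality determines the structure of the graded pieces, also along the singular fibers of $f_m$.

\begin{proposition}\label{filt}
The filtration $(\sF^j)$ can be refined to a descending chain of coherent ideals $\sF^{j,i}$, $0\leq i\leq 5j$, ordered lexicographically by $(j,-i)$, such that $\sF^{j,5j}=\sF^j$ and the following holds.
\begin{enumerate}
\item $\sF^{j,i}\sF^{j',i'}\subset\sF^{j+j',i+i'}$.
\item The associated graded algebra is $f_m^*\sA$ for a bigraded $\sO_C$-subalgebra
$$\sA=\bigoplus\sA_{j,i}\ \subset\ \bigoplus\sS_j\otimes S^i(R^{\oplus m}).$$
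In particular $\sF^1=\sI$.
\item Pull-back by a projection $X^{m'}\to X^m$ respects the chains. The induced map of graded algebras comes from the corresponding inclusion $R^{\oplus m}\subset R^{\oplus m'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The $\sO_{Y_m}$-module $\sG^j=\sF^j/\sF^{j+1}$ is unipotent of length $\leq 3j+3$, and $\sG^0$ is basic. Restriction to the diagonal gives a map $\sG^j\to f^*\sS_j$. By the maximality of $\sF^{j+1}$, this map kills no non-zero unipotent subsheaf.

For any unipotent $\sO_{Y_m}$-module $\sH$, the map $f_m^*f_{m*}\sH\to\sH$ is injective. Indeed, by Lemma \ref{unip} its kernel is $f_m^*\sK$ with $\sK\subset f_{m*}\sH$, and $\sK=0$ by adjunction. We can therefore define an increasing filtration of $\sG^j$ by
$$\sG^j_{-1}=0,\qquad \sA_{j,i}=f_{m*}(\sG^j/\sG^j_{i-1}),\qquad \sG^j_i/\sG^j_{i-1}=f_m^*\sA_{j,i}.$$
Adjunction and induction on $i$ give the following property.

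\vskip .2cm \noindent
$(*)$ \emph{Let $\sH$ be an $\sO_{Y_m}$-module with a filtration $0=\sH_{-1}\subset\sH_0\subset\sH_1\subset\cdots$ whose quotients are basic. Then every map $\sH\to\sG^j$ sends $\sH_i$ into $\sG^j_i$.}

\vskip .2cm \noindent
By the bounds on the length, $\sG^j_{5j}=\sG^j$. Let $\sF^{j,i}\subset\sF^j$ be the preimage of $\sG^j_i$.

Restriction to the diagonal induces a map $\res:\sA_{j,0}\to\sS_j$. It is injective, because the pull-back of its kernel is a unipotent subsheaf of $\sG^j$ killed by $\sG^j\to f^*\sS_j$. For $i\geq 1$, the extension $\sG^j_i/\sG^j_{i-2}$ has a connecting map
$$\partial:\sA_{j,i}\longrightarrow\sA_{j,i-1}\otimes R^{\oplus m}.$$
It is injective too, because $f_{m*}(\sG^j_i/\sG^j_{i-2})=\sA_{j,i-1}$. Consequently all $\sA_{j,i}$ are locally free.

Applying $(*)$ to the multiplication $\sG^j\otimes\sG^{j'}\to\sG^{j+j'}$ now proves (1) and makes $\sA$ an algebra. Put $\partial=0$ on $\sA_{j,0}$. If $x_a$ are local lifts to $\sG^j_i$ of a section $x$ of $\sA_{j,i}$, then $\partial x$ is represented by the cocycle $x_a-x_b$. The identity
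$$x_ay_a-x_by_b=(x_a-x_b)y_a+x_b(y_a-y_b)$$
shows that $\partial$ is a derivation. So each local section $u$ of $(R^*)^{\oplus m}$ defines a derivation $\partial_u$ of $\sA$.

These derivations commute. Indeed, two successive connecting maps compose to zero, and the second is given by cup product with the extension class. So $\partial\partial x\in\sA_{j,i-2}\otimes(R^{\oplus m})^{\otimes 2}$ maps to zero in $\sA_{j,i-2}\otimes R^2f_{m*}\sO$. By \eqref{cup} and the K\"unneth formula on $F^m$, the sheaf map $\Lambda^2(R^{\oplus m})\to R^2f_{m*}\sO$ is injective. Hence $\partial\partial x$ is symmetric.

To a section $x$ of $\sA_{j,i}$ we attach the polynomial
$$u\longmapsto\frac{1}{i!}\res(\partial_u^ix),$$
which is a section of $\sS_j\otimes S^i(R^{\oplus m})$. This assignment is multiplicative by the Leibniz rule. It is injective because $\res$ and $\partial$ are injective and the $\partial_u$ commute. This proves (2).

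For (3), mark the objects on $X^{m'}$ with a prime. The ideal $p^*\sF^j+(\sI')^j$ is admissible, and its restriction to the diagonal lies in $\sJ^j$. So it is contained in $(\sF')^j$. The resulting map from the pull-back of $\sG^j$ to $(\sG')^j$ is filtered by $(*)$. It gives maps $\sA_{j,i}\to\sA'_{j,i}$ compatible with $\res$ and $\partial$, and (3) follows.
\end{proof}

\section{Vanishing orders and algebraicity}

We first turn Proposition \ref{filt} into a valuation. Take the Harder--Narasimhan filtrations of $V_1$, $V_2$ and $(R^*)^{\oplus m}$, and let $E_1,\dots,E_L$ be all their semistable quotients, of ranks $r_b$ and slopes $\mu_b$. Then $\mu_b>0$ if $E_b$ comes from $V_1$ or $V_2$, and $\mu_b\geq 0$ otherwise. The algebra $\sS\otimes\Sym(R^{\oplus m})$ has a lexicographic filtration with graded algebra $\Sym(\bigoplus E_b^*)$. We intersect it with each $\sA_{j,i}$ and refine the chain $(\sF^{j,i})$ accordingly. The graded pieces are still pull-backs of vector bundles on $C$.

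Let $h$ be a germ of a holomorphic function on $X^m$ at a point of $Y_m$. If $h$ lies in all $\sF^j$, we put $v(h)=\infty$. Otherwise its position in the chain is a multidegree $v(h)=(v_1,\dots,v_L)$, and $h$ has a non-zero \emph{symbol} in
$$f_m^*(S^{v_1}E_1^*\otimes\dots\otimes S^{v_L}E_L^*).$$
Here $j$ is the sum of the $v_b$ belonging to $V_1$ plus twice the sum of those belonging to $V_2$, and $i\leq 5j$ is the sum of the others. Hence, for a constant $c>0$,
\begin{equation}\label{deg}
\sum v_b\leq 6j,\qquad \sum v_b\mu_b\geq cj.
\end{equation}
At smooth points of $Y_m$, values are additive and symbols are multiplicative. By Proposition \ref{filt}(3), both are preserved by pull-back under projections.

For a coherent ideal $\fa$, let $v(\fa)$ be the least value of its germs at a point of $Y_m$. This does not depend on the point, since $Y_m$ is a variety and the graded pieces are locally free. We have $v(\fa\fb)=v(\fa)+v(\fb)$. So the largest coherent ideal $\fp$ with $v(\fp)=\infty$ is the ideal of a subvariety
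$$M=M_m\subset X^m$$
containing $Y_m$. Every non-zero coherent ideal of $\sO_M$ has finite value. The variety $M_m$ contains the diagonal, because $\bigcap\sJ^j$ is zero along $Y$. Since projections preserve values,
\begin{equation}\label{onto}
p(M_{m'})=M_m\quad\text{for every projection }p,\qquad M_1=X.
\end{equation}

Next we specialize meromorphic maps. Let $P=P_m$ be the fiber product over $C$ of the bundles of lines in the $E_b$; it is a projective manifold. Let $\xi_b$ be the class of $\sO(1)$ on the $b$-th factor. Choose a model $\tilde Y_m\to Y_m$ which is an isomorphism over the smooth locus, and set
$$W=W_m=\tilde Y_m\times_CP.$$
This is a compact K\"ahler manifold, and the general fiber of $W\to P$ is $F^m$. Symbols of value $v$ are local sections of a line bundle $\sO_W(v)$ of class $\sum v_b\xi_b$.

Let $\fa\subset\sO_M$ be a non-zero coherent ideal of value $v$, with local generators $h_0,\dots,h_r$. Let $\sigma_i$ be the symbol of $h_i$ if $v(h_i)=v$, and $0$ otherwise. The $\sigma_i$ generate $\fc\otimes\sO_W(v)$ for a non-zero ideal $\fc\subset\sO_W$. They satisfy every homogeneous relation satisfied by the $h_i$, with coefficients restricted to $Y_m$. So $[\sigma_0:\dots:\sigma_r]$ defines a meromorphic map
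$$s_\fa:W\dashrightarrow\mathrm{Bl}_\fa M$$
over $M$. On a model of $W$ where $\fc$ becomes $\sO(-D)$, it is holomorphic and
\begin{equation}\label{pull}
s_\fa^*\sO(1)=\sO_W(v)\otimes\sO(-D).
\end{equation}
Since symbols are multiplicative, $s_{\fa\fb}$ lifts $s_\fa$.

A meromorphic map $g:M\dashrightarrow Q$ to a variety becomes holomorphic on some $\mathrm{Bl}_\fa M$. Its composite with $s_\fa$ does not depend on $\fa$. We call it the \emph{specialization} $g_W:W\dashrightarrow Q$. A projection $p$ induces a dominant meromorphic map $p_W:W_{m'}\dashrightarrow W_m$, given by $Y_{m'}\to Y_m$ and by linear projections $P_{m'}\dashrightarrow P_m$. Since $p$ preserves symbols,
\begin{equation}\label{funct}
(g\circ p)_W=g_W\circ p_W.
\end{equation}

Finally we measure vanishing at one point. Put
$$t=\dim Y_m=mk+1,\qquad \rho=\sum r_b=n-k-1+mq.$$
Fix a smooth point $o\in Y_m$ and germs $z_1,\dots,z_t\in\sO_{X^m,o}$ which restrict to coordinates on $Y_m$ centered at $o$. With $\fz=(z_1,\dots,z_t)$, define for $J\geq 1$
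$$\fb_J=\sum_{j=0}^J\fz^{J-j}\sF^j\subset\sO_{X^m,o}.$$
Then $\fb_J\fb_{J'}\subset\fb_{J+J'}$. All graded pieces of our chain are finite free $\bC\{z\}$-modules at $o$. This has two consequences.
\begin{enumerate}
\item[(a)] \emph{The colength of $\fb_J$ is $O(J^{t+\rho})$.} Indeed, $\fb_J\supset\fz^J+\sF^J$, and $\sO/\sF^J$ has rank $O(J^\rho)$ by \eqref{deg}.
\item[(b)] \emph{If $h\in\fb_J$ lies in $\sF^j\setminus\sF^{j+1}$ with $j\leq J$, its symbol vanishes to order at least $J-j$ at $o$.} Indeed, $h\in\fz^{J-j}+\sF^{j+1}$, and each step of the chain in $\sO/\sF^{j+1}$ is a direct summand over $\bC\{z\}$.
\end{enumerate}
We regard $\fb_J$ also as an ideal of $\sO_M$ with zero set $\{o\}$. Fix a K\"ahler class $\omega$ on $X^m$.

\begin{lemma}\label{bound}
There is a constant $K$, independent of all the following data, with this property. Let $\pi:\tilde M\to M$ be a model with $\fb_J\sO_{\tilde M}=\sO(-G_J)$, and let $s$ be the specialization of $\pi^{-1}$. Let $\alpha$ be a nef class on $\tilde M$ which has degree $0$ on all curves and satisfies $s^*\alpha=0$ on a model of $W$. If $\eps,\lambda>0$ and $\alpha+\eps\omega-\lambda G_J$ is big, then
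$$\lambda J\leq K\eps.$$
\end{lemma}

\begin{proof}
After passing to a higher model, $\alpha+\eps\omega-A$ is K\"ahler for some divisor $A\geq\lambda G_J$. Let $\pi$ be the blow-up of $\fa_0$, with $\fa_0\sO_{\tilde M}=\sO(-A_0)$. Enlarging $A$ slightly, we may assume that it is rational and that its support contains $A_0$.

The classes $\alpha$ and $\omega$ have degree $0$ on the curves contracted by $\pi$. So $-A+\delta A_0$ is $\pi$-nef for small $\delta>0$, and $-A$ is $\pi$-ample. For large and divisible $l$, the sheaf $\fa=\pi_*\sO(-lA)$ therefore generates $\sO(-lA)$. It is an ideal of $\sO_M$, because $\pi_*\sO(-l'A_0)=\fa_0^{l'}$ for large $l'$. Let $v$, $j$, $\fc$, $D$ be attached to $\fa$ as above.

The ideal $\fa$ lies in the integral closure of $\fb_J^{\lfloor l\lambda\rfloor}$. By Rees' theorem \cite{Re61} it lies in $\fb_J^{\lfloor l\lambda\rfloor-l_0}$, with $l_0$ independent of $l$. Fix $w\in W$ over $o$. By (b),
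\begin{equation}\label{lower}
J(\lfloor l\lambda\rfloor-l_0)\leq j+\ord_w\fc.
\end{equation}

We now bound the right hand side. By \eqref{pull}, the class
$$s^*(l\alpha+l\eps\omega-lA)=l\eps\omega+\sum v_b\xi_b-D$$
is nef on a model of $W$. Let $\phi$ be the class of a fiber over $C$. Since $E_b$ is semistable, $\eta_b=\xi_b+\mu_b\phi$ is nef and $\eta_b^{r_b}=0$ \cite[6.4.B]{La04}. Intersecting with $\omega^{t-1}\prod\eta_b^{r_b-1}$, and using that $D$ is effective, we get
$$\Bigl(\sum v_b\mu_b\Bigr)\int_{F^m}\omega^{t-1}\ \leq\ l\eps\int_{Y_m}\omega^t.$$
By \eqref{deg}, $j$ and all $v_b$ are at most a fixed multiple of $l\eps$.

The same nefness shows that the class $l\eps\omega+\sum v_b\xi_b$ on $W$ contains a closed positive current with Lelong number at least $\ord_w\fc$ at $w$. Lelong numbers are bounded by a fixed multiple of the mass, and the mass depends linearly on the class. So $j+\ord_w\fc\leq Kl\eps$ for a fixed $K$. Divide \eqref{lower} by $l$ and let $l\to\infty$.
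\end{proof}

\begin{proposition}\label{dim}
$\dim M_m\leq n-k+m(k+q)$.
\end{proposition}

\begin{proof}
The right hand side is $t+\rho$. Let $\nu=\dim M$. Lech's inequality \cite{Le60}
$$e(\fb_J)\leq\nu!\;e(\sO_{M,o})\,\dim_\bC(\sO_{M,o}/\fb_J)$$
and (a) give $e(\fb_J)=O(J^{t+\rho})$. Hence
$$(\omega-\lambda G_J)^\nu=\omega^\nu-\lambda^\nu e(\fb_J)>0$$
for $\lambda=c_0J^{-(t+\rho)/\nu}$, with $c_0>0$ independent of $J$. By Lemma \ref{mass}, $\omega-\lambda G_J$ is big. By Lemma \ref{bound} with $\alpha=0$, the numbers $J^{1-(t+\rho)/\nu}$ are bounded. Thus $\nu\leq t+\rho$.
\end{proof}

\begin{proposition}\label{moish}
Let $g:M\dashrightarrow Q$ be a dominant meromorphic map to a variety. If the image of $g_W$ is Moishezon, then $Q$ is Moishezon.
\end{proposition}

\begin{proof}
The variety $Q$ is in class $\sC$. Under a blow-up, the preimage of a Moishezon subvariety has Moishezon components. So we may replace $Q$ by a model.

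Suppose that $Q$ is not projective. Take a model $\tilde M$ on which $g$ is holomorphic and $\fb_1$ is invertible. Let $\alpha$ be the pull-back to $\tilde M$ of the class on $Q$ given by Proposition \ref{nef}. It is nef and non-zero, and has degree $0$ on all curves. By (3) in Section 2, $s^*\alpha=0$, and $\alpha$ vanishes on models of the components of $G_1$, which are projective. With $\nu=\dim M$ we obtain
$$(\alpha+\eps\omega-\lambda G_1)^\nu=(\alpha+\eps\omega)^\nu-\lambda^\nu e(\fb_1)\geq\eps^{\nu-1}\,\alpha\cdot\omega^{\nu-1}-\lambda^\nu e(\fb_1).$$
Since $\omega$ is nef and big on $\tilde M$, there is a K\"ahler class $\kappa$ with $\omega-\kappa$ pseudo-effective, and $\alpha\cdot\omega^{\nu-1}\geq\alpha\cdot\kappa^{\nu-1}>0$. So Lemma \ref{mass} applies with $\lambda=c_0\eps^{1-1/\nu}$, where $c_0>0$ is independent of $\eps$. Lemma \ref{bound} gives $c_0\eps^{1-1/\nu}\leq K\eps$, which is false for small $\eps$.
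\end{proof}

\section{The algebraic dimension}

We now let $m$ vary. The stabilization argument below imitates the construction of canonical bases from indiscernible sequences in model theory.

\begin{proof}[Proof of Theorem \ref{main}]
For $x\in M_m$ put
$$L_x=\{w\in X\mid (x,w)\in M_{m+1}\}.$$
For general $x$ this set has pure dimension $\dim M_{m+1}-\dim M_m$. By \eqref{onto}, deleting coordinates of $x$ can only enlarge $L_x$, and takes general points to general points. So these dimensions do not increase with $m$. Let $r$ be their eventual value. By Proposition \ref{dim},
$$r\leq k+q.$$
Fix $m$ for which the value $r$ is attained.

For general $(x,w)\in M_{m+1}$, let $g(x,w)$ be the unique irreducible component of $L_x$ through $w$, and let $h(x)$ be the cycle $L_x$. These define meromorphic maps from $M_{m+1}$ and $M_m$ to the space of $r$-cycles of $X$ \cite{Ba75}. For $g$, one sees this from the Stein factorization of the map from a model of $M_{m+1}$ to $M_m$. Let $Q$ be the image of $g$. We claim that $Q$ is Moishezon.

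Write a general point of $W_{m+1}$ as $(y,z;u)$, with $u\in P_{m+1}$, $y\in F^m$ and $z\in F$, where $F$ is the fiber over the image of $u$ in $C$. We show that $g_W(y,z;u)$ depends on neither $y$ nor $z$.

Let $(x,x',w)$ be a general point of $M_{2m+1}$, with $x,x'\in M_m$. The component of $L_{(x,x')}$ through $w$ has dimension $r$ and lies in $L_x\cap L_{x'}$. Therefore $g(x,w)=g(x',w)$. In other words $g\circ p=g\circ p'$ for the two corresponding projections, and \eqref{funct} gives
$$g_W\circ p_W=g_W\circ p'_W$$
on $W_{2m+1}$. The right hand side does not depend on the first $m$ coordinates in $F$. As $p_W$ is dominant, $g_W$ does not depend on $y$.

Next, the support of $g(x,w)$ lies in the support of $h(x)$. Inclusion of supports is a closed condition on pairs of cycles. So it holds everywhere on a model of $M_{m+1}$ on which both maps are holomorphic, and it passes to the specializations. By \eqref{funct}, the cycle $g_W(y,z;u)$ is thus supported in the $r$-cycle $h_W(y;\bar u)$, where $\bar u$ is the image of $u$ in $P_m$. All cycles in $Q$ have the same volume, so for fixed $(y,u)$ there are only finitely many possibilities. Since $F$ is connected, $g_W$ does not depend on $z$.

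Hence $g_W$ factors meromorphically through the projective manifold $P_{m+1}$, and its image is Moishezon. Proposition \ref{moish} proves the claim.

Let $U\subset Q\times X$ be the image of $M_{m+1}$ under $(x,w)\mapsto(g(x,w),w)$. The variety $U$ maps onto $Q$ with fibers of dimension at most $r$, so $\dim U-a(U)\leq r$. It also maps onto $X$. By \eqref{ueno},
$$n-a(X)\leq\dim U-a(U)\leq r\leq k+q\leq 2k.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{double}]
The global sections of $N_{Z/X}$ map $Z$ to a Grassmannian. Take the product of this map with the given one, and let $f:Z\to B$ be its Stein factorization. Then $B$ is normal and projective of dimension $a(Z)$, and $N_{Z/X}=f^*V$ with $V$ globally generated. A non-zero map from a globally generated bundle to $\sO$ splits. So $H^0(B,V^*)=0$, and in particular $\dim B>0$.

By repeated use of the lemma of Enriques--Severi--Zariski, $H^0(C,V^*|_C)=0$ for a general complete intersection curve $C$ of suitable high degrees. A globally generated bundle on a curve without trivial quotient is ample \cite[6.1.7]{La04}. Hence $V$ is generically ample.

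It remains to check the condition on $F$. The general fiber of the sheaf $\sH=f_*\Omega^1_{Z/B}$ is $H^0(F,\Omega^1_F)$. The kernel of $f^*\sH\to\Omega^1_{Z/B}$ defines a meromorphic map over $B$ from $Z$ to a relative Grassmannian of $\sH$, which is projective. Since $\dim B=a(Z)$, this map is constant on the general fiber $F$. So the space of $1$-forms on $F$ vanishing at a general point does not depend on the point, and must be zero. Thus the Albanese map of $F$ is generically submersive, and Theorem \ref{main} applies.
\end{proof}

\section{Examples}

Our examples are variations on Serre's ruled surface over an elliptic curve. Here $\bP(\sH)$ denotes the space of one-dimensional quotients. We use that $a(X)$ is the largest Iitaka dimension of a line bundle on $X$.

\begin{lemma}\label{serre}
Let $S$ be a compact manifold, and let $0\to\sO_S\to\sH\to\sO_S^{\oplus r}\to 0$ be defined by linearly independent classes $\eta_1,\dots,\eta_r\in H^1(S,\sO_S)$. Then $h^0(S,S^l\sH)=1$ for all $l\geq 0$.
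\end{lemma}

\begin{proof}
The bundle $S^l\sH$ is filtered by the $S^e\sH$, $e\leq l$, with trivial quotients. The leading term of a non-zero section is a homogeneous polynomial $\Psi\neq 0$ of some degree $e$ in $r$ variables. The connecting map sends it to $\sum\eta_i\otimes\partial\Psi/\partial x_i$. This must vanish, so $e=0$.
\end{proof}

The next two examples prove Theorem \ref{sharp}.

\begin{example}
Let $k\geq 2$ and $n=2k+b$ with $b\geq 0$. Take a torus $T$ of dimension $k$ without divisors. Let $\sH$ be given by a basis of $H^1(T,\sO_T)$, and put $X=\bP(\sH\oplus\sO_T^{\oplus b})$. This is a K\"ahler manifold of dimension $n$. The section of $\sH$ defines the hypersurface
$$Z=T\times\bP^{k+b-1}\subset X,$$
whose normal bundle is the pull-back of $\sO(1)$ from the second factor. Thus $F=T$ and $\dim Z-a(Z)=k$.

If $\sO_X(l)\otimes L$ has a section, with $L\in\operatorname{Pic}(T)$, then $L$ has a section and so is trivial. By Lemma \ref{serre}, the section ring of $\sO_X(1)$ is a polynomial ring in $b+1$ variables. Hence $a(X)=b=n-2k$.
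\end{example}

\begin{example}
Let $n\geq 4$. Take a non-algebraic torus $S$ which is an extension of an abelian variety $A$ of dimension $n-2$ by an elliptic curve $E$. All divisors on $S$ come from its algebraic reduction $A$ \cite[\S 10]{Ue75}. Let $B=\{\tau=0\}\subset A$ be a smooth ample divisor and $L$ the pull-back of $\sO_A(2B)$ to $S$. Choose $\eta\in H^1(S,\sO_S)$ non-zero on $E$. The class $\tau^2\eta\in H^1(S,L)$ defines
$$0\to\sO_S\to\sH\to L^{-1}\to 0,$$
and we set $X=\bP(\sH)$. The sequence splits over the preimage of the scheme $2B$. The resulting quotient $\sH\to\sO$ gives a section $Z\subset X$ over the preimage of $B$. Its normal bundle is the pull-back of $\sO_B(B)\oplus\sO_B(2B)$, and $F=E$.

If $\sO_X(l)\otimes L'$ has a section, with $L'\in\operatorname{Pic}(S)$, then some $L'\otimes L^{-e}$ has one, so $L'$ comes from $A$. By Lemma \ref{serre}, the space of sections of $\sO_X(l)\otimes L'$ on the general fiber of $X\to A$ is one-dimensional. Hence $a(X)=n-2$.
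\end{example}

Theorem \ref{double} needs the algebraic reduction of $Z$ to be holomorphic.

\begin{example}
Let $S$ be a K3 surface with $\operatorname{Pic}(S)=0$. A basis of $H^1(S,\Omega^1_S)$ defines
$$0\to\Omega^1_S\to\sH_0\to\sO_S^{\oplus 20}\to 0.$$
Since $H^0(S,S^i\Omega^1_S)=0$ for $i>0$ \cite{Ko80}, a section of $S^l\sH_0$ is determined by its image in $S^l\bC^{20}$. The argument of Lemma \ref{serre} shows that it vanishes if $l>0$. So $a(\bP(\sH_0))=0$.

Multiply the extension class by a linear form $\tau$ on $\bP^2$. We get an extension $\sH$ of $\sO^{\oplus 20}$ by $\Omega^1_S\boxtimes\sO(1)$ on $S\times\bP^2$. The manifold $X=\bP(\sH)$ is bimeromorphic to $\bP(\sH_0)\times\bP^2$, so $\dim X-a(X)=25-2=23$. The hypersurface $Z=\{\tau=0\}$ has a non-trivial globally generated normal bundle. The extension splits where $\tau=0$, so $Z$ dominates $\bP^1\times\bP^{19}$ meromorphically, and $\dim Z-a(Z)\leq 4$.
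\end{example}

The following remains open.

\begin{question}\label{qu}
In Theorem \ref{main}, suppose that $V$ is ample but make no assumption on $F$. Is it still true that $a(X)\geq n-2\dim F$?
\end{question}

The answer is yes if $Z$ is projective. In that case $f^*V$ is generically ample, and Theorem \ref{main} applied to the identity of $Z$ shows that $X$ is projective. This also settles the case $\dim F=1$: a curve of genus at most $1$ has surjective Albanese map, and if the genus is at least $2$, then $K_Z$ is big over $B$ and $Z$ is projective.

\end{document}
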